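\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\half}{\tfrac12}
\newcommand{\Span}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}

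\begin{document}
\title{Compact Bonnet pairs in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the global Bonnet problem in hyperbolic $3$-space: there are
two isometric, non-congruent, real analytic immersed tori with the same
non-constant mean curvature function.  When the mean curvature is
allowed to be constant, we find three.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Background}

A \emph{Bonnet pair} in a $3$-dimensional space form consists of two
non-congruent immersions of a surface which induce the same metric and
have the same mean curvature function.  Local examples have been known
since Bonnet \cite{Bonnet}.  For a compact oriented surface in any of
$\R^3$, $S^3$ or $H^3$, Lawson--Tribuzy \cite{LT} proved that a metric
and a non-constant mean curvature function belong to at most two
immersions, up to congruence.  The \emph{global Bonnet problem} asks
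whether compact Bonnet pairs exist at all.  Matters stand as follows in
the three geometries:
\begin{description}
\item[Euclidean space] Bianchi \cite{Bianchi} and
Kamberov--Pedit--Pinkall \cite{KPP} obtain Bonnet pairs by integrating
closed $1$-forms attached to an isothermic surface (see also
\cite{BHPS}).  Bobenko--Hoffmann--Sageman-Furnas \cite{BHS} solved the
resulting period problem and so found real analytic Bonnet tori.  They
note that it is not known whether a compact Bonnet pair can have
\emph{constant} mean curvature, a question still listed as open in
\cite[Remark~18]{SV}.
\item[The sphere] Here there are easy examples: precompose the standard
covering of the Clifford torus by $\R^2$ with a suitable rational
rotation and pass to a common period lattice.  The local problem is
integrable, by work of Springborn \cite{Springborn}.
\item[Hyperbolic space] Tori of constant mean curvature were constructed
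by Walter \cite{Walter}, Bobenko \cite{Bobenko} and Umehara--Yamada
\cite{UY} but, to our knowledge, no compact Bonnet pair has been found.
There are no homogeneous tori to start from, and the periods of
$1$-forms which govern the Euclidean problem are replaced by two
holonomy representations in $\mathrm{PSL}(2,\C)$.
\end{description}

\subsection*{Manifesto}

We settle the hyperbolic case.  First, the bound of Lawson--Tribuzy is
attained:

\begin{mainthm}\label{th:A}
There is a real analytic Riemannian torus with two real analytic
isometric immersions into $H^3$ which have the same non-constant mean
curvature function and whose images are not related by any isometry of
$H^3$.
\end{mainthm}

Second, the bound fails for constant mean curvature.  Recall that a
compact surface in $H^3$ of constant mean curvature $H$ has $|H|>1$.

\begin{mainthm}\label{th:B}
For each $H$ in a dense subset of $(1,\infty)$, there is a real analytic
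Riemannian torus with three isometric immersions into $H^3$, all of
constant mean curvature $H$, no two of whose images are related by an
isometry of $H^3$.
\end{mainthm}

In particular, in hyperbolic space, the associated family of a compact
surface of constant mean curvature can contain further compact surfaces.

Our point of departure is the approach to isothermic surfaces of
Burstall--Donaldson--Pedit--Pinkall \cite{BDPP}.  They encode such a
surface in a pencil of flat connections $\D+t\eta$ and show that a
Darboux transform changes the whole pencil by a gauge transformation
which is rational in $t$.  Being rational, this gauge transformation also
preserves holonomy at \emph{non-real} values of $t$.

We shall see that a Bonnet pair in $H^3$ gives an isothermic surface in
$H^4$, and that the holonomy of both members of the pair can be read off
from the single connection $\D+i\eta$.  Suitable Darboux transforms
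therefore take compact Bonnet pairs to compact Bonnet pairs.  They need
not preserve constancy of the mean curvature, and this is how we pass
from Theorem~\ref{th:B} to Theorem~\ref{th:A}.

For Theorem~\ref{th:B}, we use a spectral curve of genus six with
hexagonal symmetry.  The symmetry reduces the closing of three surfaces
to one real equation together with the requirement that one complex
number lie in $\Q(\sqrt{-3})$.  Both can be met near a nodal curve.

\subsection*{Road-map}

In \S\ref{sec:prelim}, we recall what we need from \cite{BDPP}.  The
link with Bonnet pairs, the closing condition and the Darboux transform
occupy \S\ref{sec:bonnet}.  Our Darboux transforms are those which
respect a polynomial conserved quantity, an idea that we take from
Burstall--Santos \cite{BS}.

Surfaces of constant mean curvature are constructed in \S\ref{sec:cmc}.
The framework is that of Pinkall--Sterling \cite{PS}, Hitchin
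\cite{Hitchin} and Bobenko \cite{Bobenko}, in the loop group form of
Burstall--Pedit \cite{BP} and Dorfmeister--Haak \cite{DH}.  We give the
short proofs, quoting only the Iwasawa decomposition.  The period problem
is solved in \S\ref{sec:period}.  To look for rational periods near a
degenerate curve is a strategy due to Ercolani--Kn\"orrer--Trubowitz
\cite{EKT}; the degeneration that we use has its nodes off the unit
circle.

Both theorems are then proved in \S\ref{sec:tori}.  The device of closing
a Darboux transform on a finite cover was used for isothermic tori by
Bernstein \cite{Bernstein}.

\section{Preliminaries}\label{sec:prelim}

Throughout, hyperbolic spaces have curvature $-1$, surfaces are
parametrised by $z\in\C$ and $\Lambda\subset\C$ denotes a lattice.

\subsection{Isothermic surfaces and their Darboux transforms}

View $S^4$ as the set of null lines in $\R^{5,1}$ and identify
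$\bigwedge^2\R^{5,1}$ with $\mathfrak{so}(5,1)$ by
$(a\wedge b)c=(a,c)b-(b,c)a$.  A map $\Span{X}:\C\to S^4$ is
\emph{isothermic} if there is a non-zero closed $1$-form $\eta$ with
values in the bundle $X\wedge X^\perp$ of abelian subalgebras.  We set
\[
\nabla^t=\D+t\eta .
\]
If $\psi$ is null with $(\psi,X)\neq0$, let $\Gamma(r)$ be the orthogonal
transformation which acts as $r$ on $\Span{\psi}$, as $1/r$ on $\Span{X}$
and as $1$ on $\Span{X,\psi}^\perp$.  For the symmetric $R$-space $S^4$,
the results of \cite[\S\S3.3--3.4]{BDPP} read:

\begin{thm}\label{th:BDPP}
Let $(\Span{X},\eta)$ be isothermic.  Then each $\nabla^t$ is flat.
Further, let $m\in\R^\times$ and let $\psi$ be a null,
$\nabla^m$-parallel section with $(\psi,X)$ nowhere zero.  Then there is
a closed $1$-form $\hat\eta$ with values in $\psi\wedge\psi^\perp$ such
that
\begin{equation}\label{eq:gauge}
\Gamma(1-t/m)\circ\nabla^t\circ\Gamma(1-t/m)^{-1}=\D+t\hat\eta,
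\qquad t\neq m.
\end{equation}
\end{thm}

Both sides of \eqref{eq:gauge} are rational in $t$, so the identity holds
for complex $t$ also.

\subsection{Congruent images}

The next lemma will let us tell our tori apart.

\begin{lemm}\label{th:images}
Let $f,f':\C/\Lambda\to H^3$ be real analytic conformal immersions with
the same metric $\I$ and with second fundamental forms $\II,\II'$ of
positive trace.  If an isometry $R$ of $H^3$ carries the image of $f$
onto that of $f'$, then there is a Euclidean motion $\iota$ of $\C$,
possibly reversing orientation, with $\iota^*\I=\I$ and
$\iota^*\II'=\II$.
\end{lemm}

\begin{proof}
The image of $f'$ is a finite union of embedded closed discs, one of
which must contain the image under $R\circ f$ of an open set.  On a
smaller open set, $R\circ f=f'\circ\iota$ for a local isometry $\iota$.
This satisfies $\iota^*\II'=\II$, the sign being fixed by the traces.
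Since $(\C,\I)$ is analytic, complete and simply connected, $\iota$
extends to a global isometry \cite[Chapter~VI, \S6]{KN}, and
$\iota^*\II'=\II$ persists by analyticity.  Now $\iota$ is conformal or
anti-conformal and so is a similarity of $\C$.  Comparing the suprema of
the conformal factors of $\I$ and $\iota^*\I$ shows that its ratio is
$1$.
\end{proof}

\section{Bonnet pairs and isothermic surfaces in $H^4$}\label{sec:bonnet}

\subsection{Bonnet data}

\begin{defn}
\emph{Bonnet data} $(\I,H,A,B)$ consist of a conformal metric $\I$ on
$\C$, real functions $H,A$ and a real constant $B\neq0$ such that both of
\[
\II^\pm=H\,\I+A\re\D z^2\pm B\im\D z^2
\]
satisfy the Gauss--Codazzi equations of a surface in $H^3$ with metric
$\I$.  We denote the resulting immersions by $f^\pm:\C\to H^3$, and say
that $\Lambda$-periodic data \emph{close on $\Lambda$} if both $f^\pm$
are $\Lambda$-periodic.
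\end{defn}

Thus $f^\pm$ are isometric with common mean curvature $H$.  Put
\[
\II_1=H\,\I+A\re\D z^2,\qquad \II_2=B\re\D z^2,
\]
and let $S_1,S_2$ be the corresponding $\I$-symmetric endomorphisms.
They commute, $S_2$ is trace-free and invertible, and the shape operators
of $f^\pm$ are $S_1\pm JS_2$, where $J$ is the complex structure of $\C$.

The real part of a holomorphic quadratic differential is a Codazzi
tensor.  The Gauss--Codazzi equations of either $f^\pm$ therefore say
that $\II_1$ is Codazzi and that $\I$ has curvature
$-1+\det S_1+\det S_2$.  However, these are also the
Gauss--Codazzi--Ricci equations of a surface in $H^4$ with metric $\I$
and a parallel orthonormal normal frame $N_1,N_2$ whose shape operators
are $S_1,S_2$.

Fix a unit space-like $q\in\R^{5,1}$.  Either sheet of
\[
\{X\in\R^{5,1}:(X,X)=0,\ (X,q)=-1\}
\]
is a copy of $H^4$, since $X+q$ is a unit time-like vector in $q^\perp$.
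Let $X$ be our surface in this model, so that $N_1,N_2$ are orthogonal to
$X$ and $q$, and set
\[
\eta=X\wedge\D N_2,\qquad q(t)=q+tN_2 .
\]
Then $\D\eta=0$ because $S_2$ is trace-free.  Moreover
$\eta q=-\D N_2$, while $\eta$ annihilates $X$, $N_1$ and $N_2$.  Thus
$\nabla^tq(t)=0$ and, with $D$ the Levi-Civita connection of $\I$, the
Gauss--Weingarten equations give
\begin{equation}\label{eq:GW}
\begin{gathered}
\nabla^tX=\D X,\quad \nabla^tN_1=-\D X\circ S_1,\quad
\nabla^t(N_2+tX)=-\D X\circ(S_2-t),\\
\begin{aligned}
\nabla^t_U\,\D X(V)=\D X(D_UV)&+\II_1(U,V)N_1+(\II_2-t\I)(U,V)(N_2+tX)\\
&+\I(U,V)\bigl((1+t^2)X+q(t)\bigr).
\end{aligned}
\end{gathered}
\end{equation}
We have shown:

\begin{prop}
Bonnet data determine an isothermic surface $(\Span{X},\eta)$ together
with $\nabla^t$-parallel sections $q(t)$ for which $(q(t),q(t))=1+t^2$.
\end{prop}

\subsection{The closing condition}

Suppose that the data are $\Lambda$-periodic.  Then $X,N_1,N_2$ are
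equivariant for a representation of $\Lambda$ which fixes $q$.  All our
objects therefore descend to the associated bundle
$\mathcal{V}=(\C\times\R^{5,1})/\Lambda$ over the torus.  At $t=i$, the
parallel section $q(i)$ is null, so that $\nabla^i$ induces a flat metric
connection on the complex rank $4$ bundle
\[
E=q(i)^\perp/\Span{q(i)} .
\]

\begin{prop}\label{th:closing}
The data close on $\Lambda$ if and only if $\bigwedge^2E$ has trivial
holonomy.
\end{prop}

\begin{proof}
Let $T$ be the complexified tangent bundle of the torus, with oriented
orthonormal frame $e_1,e_2$.  Consider any metric connection on
$T\oplus\Span{n_1,n_2}$ of Gauss--Weingarten type, where the normals
$n_1,n_2$ are orthonormal and have derivatives $-R_1,-R_2$ for
endomorphisms $R_a$ of $T$.  The second exterior power is the sum of
parallel subbundles $\bigwedge^\pm$ spanned by
\[
e_1\wedge e_2\pm n_1\wedge n_2
\qquad\text{and}\qquad
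JV\wedge n_1\pm V\wedge n_2,\quad V\in T.
\]
The derivative of the first section in the direction $U$ is the second
with $V=-(R_1\pm JR_2)U$, and the connection induced on the copy of $T$
is $D$.  So the connection on $\bigwedge^\pm$ depends only on $\I$ and
$R_1\pm JR_2$.

By \eqref{eq:GW}, $E$ is of this type with normals $N_1$, $N_2+iX$ and
$(R_1,R_2)=(S_1,S_2-i)$.  So is the complexification $E_\pm$ of the flat
$\R^{3,1}$-bundle of $f^\pm:\C\to H^3\subset\R^{3,1}$.  Here the normals
are the unit normal of $f^\pm$ and $if^\pm$, so that
$(R_1,R_2)=(S_1\pm JS_2,-i)$.  We conclude that
\[
\textstyle\bigwedge^+E\cong\bigwedge^+E_+,\qquad
\bigwedge^-E\cong\bigwedge^-E_-
\]
as flat bundles.  Finally, $f^\pm$ is periodic exactly when $E_\pm$ has
trivial holonomy.  This holonomy lies in $\mathrm{SO}_0(3,1)$, which acts
faithfully on each of $\bigwedge^\pm$.
\end{proof}

\subsection{Darboux transforms of Bonnet pairs}

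Let $m\in\R^\times$ and consider the linear system
\begin{equation}\label{eq:system}
\begin{gathered}
\Hess\varphi=(1+m^2)\varphi\,\I+\nu_1\II_1+\nu_2(\II_2-m\I),\\
\D\nu_1=-\II_1(\grad\varphi,\cdot),\qquad
\D\nu_2=-(\II_2-m\I)(\grad\varphi,\cdot).
\end{gathered}
\end{equation}
According to \eqref{eq:GW}, each solution defines a $\nabla^m$-parallel
section $\psi$ of $q(m)^\perp$ by
\[
(\psi,X)=\varphi,\quad(\psi,\D X)=\D\varphi,\quad
(\psi,N_1)=\nu_1,\quad(\psi,N_2+mX)=\nu_2 .
\]
The orthogonal complement of $\D X$, $N_1$ and $N_2+mX$ in $q(m)^\perp$
is spanned by $X+q(m)/(1+m^2)$, which has square $-1/(1+m^2)$.  Thus
$\psi$ is null precisely when
\begin{equation}\label{eq:null}
|\grad\varphi|^2+\nu_1^2+\nu_2^2=(1+m^2)\varphi^2 .
\end{equation}

\begin{thm}\label{th:darboux}
Let $(\I,H,A,B)$ be Bonnet data which close on $\Lambda$.  Let
$(\varphi,\nu_1,\nu_2)$ be a $\Lambda$-periodic solution of
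\eqref{eq:system} and \eqref{eq:null} for which $\varphi$ and
$\chi=\nu_2-m\varphi$ are nowhere zero.  Set
$k=H\varphi+\nu_1-A\chi/B$.  Then
\[
\hat\I=\frac{\varphi^2}{\chi^2}\,\I(S_2\,\cdot,S_2\,\cdot),\qquad
\hat H=H-\frac{k}{\varphi},\qquad
\hat A=A+\frac{Bk}{\chi},\qquad \hat B=B
\]
are Bonnet data which close on $\Lambda$.
\end{thm}

\begin{proof}
Write $\chi_a=(\psi,N_a)$, so that $\chi_1=\nu_1$, $\chi_2=\chi$ and
$(\psi,q)=-m\chi$.  Let $\pi$ be orthogonal projection onto
$\Span{X,\psi}^\perp$ and put
\[
\hat X=\frac{\psi}{m\chi},\qquad
\hat N_a=\pi N_a+\frac{\chi_a}{\varphi}\hat X
=N_a+\frac{\chi_a}{\varphi}(\hat X-X).
\]
Then $\hat X$ takes values in $H^4$, while the $\hat N_a$ are orthonormal
and orthogonal to $q$ and $\hat X$.  From $\D\psi=-m\eta\psi$, we get
\[
\D\hat X\equiv\frac{\varphi}{\chi}\,\pi\,\D X\circ S_2\mod\psi .
\]
Hence $\hat X$ is an immersion with metric $\hat\I$ and normal frame
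$\hat N_1,\hat N_2$.  Note that $\hat\I$ is conformal because $S_2^2$ is
scalar.

The vectors $\D\hat X$, $\hat N_a$ and $\D\hat N_a$ are all orthogonal to
$\psi$, so their inner products are unchanged by applying $\pi$.  This
gives $(\D\hat N_1,\hat N_2)=0$ along with second fundamental forms
\[
\hat\II_a=\frac{\varphi}{\chi}\,
\I\Bigl(\bigl(S_a+\frac{\chi_a}{\varphi}\bigr)\cdot,S_2\,\cdot\Bigr)
-\frac{\chi_a}{\varphi}\,\hat\I .
\]
Since $S_1=H+(A/B)S_2$, these reduce to
$\hat\II_1=\hat H\,\hat\I+\hat A\re\D z^2$ and
$\hat\II_2=B\re\D z^2$.  We therefore have $\Lambda$-periodic Bonnet data
with isothermic surface $\hat X$.  As $\hat X$ and the $\hat N_a$ are
sections of $\mathcal{V}$, the underlying bundle over the torus is
unchanged.

Now apply Theorem~\ref{th:BDPP}.  We have
\[
q(t)=\frac{(t-m)\chi}{\varphi}X-\frac{1}{\varphi}\psi+\pi q(t),
\qquad\text{whence}\qquad
\Gamma(1-t/m)\,q(t)=q+t\hat N_2 .
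\]
By \eqref{eq:gauge}, this last section is $(\D+t\hat\eta)$-parallel, so
that $\hat\eta q=-\D\hat N_2$.  As $\hat\eta$ takes values in
$\hat X\wedge\hat X^\perp$, it follows that
$\hat\eta=\hat X\wedge\D\hat N_2$.  Thus $\D+t\hat\eta$ is the pencil of
the new data, and $\Gamma(1-i/m)$ induces an isomorphism $E\cong\hat E$
of flat bundles over the torus.  Proposition~\ref{th:closing} completes
the proof.
\end{proof}

\section{Constant mean curvature and hexagonal symmetry}\label{sec:cmc}

We now need some data which close.  Set $\epsilon=e^{i\pi/3}$ and
$\omega=\epsilon^2$.  For $\sigma=\rho+i\delta$ with $\rho>0$ and
$0<\delta<\pi/3$, the polynomial
\[
a(\lambda)=(\lambda^6-2\lambda^3\cosh3\sigma+1)
(\lambda^6-2\lambda^3\cosh3\bar\sigma+1)
\]
has real coefficients and twelve simple roots, and satisfies
$a(\omega\lambda)=a(\lambda)$.

\subsection{Polynomial Killing fields}

Let $\cP$ be the set of $\mathfrak{sl}(2,\C)$-valued Laurent polynomials
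$\xi=\sum_{j=-1}^6\xi_j\lambda^j$ such that
\[
\xi_{-1}\in i\R_{>0}\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\xi^*=-\lambda^{-5}\xi\ \text{ for $|\lambda|=1$},\qquad
\det\xi=\frac{a(\lambda)}{4\lambda}.
\]
This set is not empty: with
$\beta=e^{-3\rho}(\lambda^3-e^{3\sigma})(\lambda^3-e^{3\bar\sigma})$, it
contains
\[
\frac i2\begin{pmatrix}0&\lambda^{-1}\beta(\lambda)\\
\lambda^6\beta(1/\lambda)&0\end{pmatrix}.
\]

The Iwasawa decomposition \cite[Theorem~8.1.1]{PrS} writes any smooth
loop $S^1\to\mathrm{SL}(2,\C)$, uniquely and smoothly, as a product
$FF_+$.  Here $F$ takes values in $\mathrm{SU}(2)$, while $F_+$ extends
holomorphically to the unit disc with $F_+(0)$ upper triangular with
positive diagonal.  For $\xi\in\cP$ and $\bz=(z_0,z_1,z_2)\in\C^3$, we
factorise
\[
\exp\bigl((z_0+z_1\lambda^{-1}+z_2\lambda^{-2})\xi\bigr)=FF_+
\]
and set $\bz\cdot\xi=F^{-1}\xi F=F_+\xi F_+^{-1}$.

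\begin{lemm}\label{th:action}
This is an action of $\C^3$ on $\cP$ with discrete stabilisers.
\end{lemm}

\begin{proof}
The first expression for $\bz\cdot\xi$ gives the reality condition.  The
second shows that it has no powers of $\lambda$ below $-1$, hence none
above $6$, and that its first coefficient has the right form.  If $F'F'_+$
is the factorisation belonging to $\bz'$ and $\bz\cdot\xi$, then
$(FF')(F'_+F_+)$ is that belonging to $\bz+\bz'$ and $\xi$.  So we have
an action.

If the stabiliser of $\xi$ is not discrete, it contains a line $\R\bz$.
The derivative $\zeta$ of $F$ along this line at $0$ then commutes with
$\xi$.  Now $\zeta$ is skew-Hermitian on the circle and has the same
polar part as $(z_0+z_1\lambda^{-1}+z_2\lambda^{-2})\xi$.  It is
therefore a non-zero Laurent polynomial with powers between $-3$ and $3$.
On the other hand, $\xi$ has no zeros in $\C^\times$, the roots of $a$
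being simple.  Hence $\zeta$ is $\xi$ times a scalar Laurent polynomial,
and its extreme powers differ by at least $7$.  This is a contradiction.
\end{proof}

\subsection{The surfaces}

Take $\bz=(z,0,0)$ and define $u=u_\xi:\C\to\R$ by requiring the non-zero
entry of $(\bz\cdot\xi)_{-1}$ to be $\frac i2e^{u(z)}$.  The condition on
the determinant then makes the lower left entry of $(\bz\cdot\xi)_0$
equal to $\frac i2e^{-u}$.  Since
$F^{-1}\D F=(\bz\cdot\xi)\D z-\D F_+F_+^{-1}$ is skew-Hermitian on the
circle, we find
\begin{equation}\label{eq:alpha}
F^{-1}\D F=\frac12\begin{pmatrix}
u_z\D z-u_{\bar z}\D\bar z&i\lambda^{-1}e^u\D z+ie^{-u}\D\bar z\\
ie^{-u}\D z+i\lambda e^u\D\bar z&-u_z\D z+u_{\bar z}\D\bar z
\end{pmatrix},\qquad F|_{z=0}=1.
\end{equation}
Here the diagonal is dictated by the coefficient of $\lambda^{-1}$ in the
Maurer--Cartan equation.  The rest of that equation reads
$2u_{z\bar z}+\sinh2u=0$, so $u$ is real analytic.  By \eqref{eq:alpha},
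$F=F_\lambda$ is determined by $u$ and extends holomorphically to all
$\lambda\in\C^\times$.

Following Bobenko \cite{Bobenko}, we obtain two kinds of surface.  First,
realise $H^3$ as the positive Hermitian matrices of determinant $1$, with
quadratic form $-\det$.  For $\lambda=e^{-s+i\theta}$ with $s>0$, the map
$f_\lambda=F_\lambda F_\lambda^*$ has unit normal
$F_\lambda\diag(1,-1)F_\lambda^*$.  Relative to $F_\lambda$, their
derivatives are off-diagonal, with upper right entries
$ie^{-i\theta}\sinh s\,e^u\D z$ and
$-i(e^{-i\theta}\cosh s\,e^u\D z+e^{-u}\D\bar z)$.  Thus $f_\lambda$ has
fundamental forms
\begin{equation}\label{eq:H3}
\I=\sinh^2\!s\;e^{2u}|\D z|^2,\qquad
\II=\coth s\;\I+\sinh s\,\re(e^{-i\theta}\D z^2).
\end{equation}
Second, for $0<\tau<\pi$, the map
\[
G_\tau=F_{e^{i\tau}}F_{e^{-i\tau}}^{-1}:\C\to\mathrm{SU}(2)=S^3
\]
has unit normal $F_{e^{i\tau}}\diag(-i,i)F_{e^{-i\tau}}^{-1}$.  The same
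computation gives its fundamental forms as
\begin{equation}\label{eq:S3}
\sin^2\!\tau\;e^{2u}|\D z|^2,\qquad
\sin\tau\cos\tau\,e^{2u}|\D z|^2+\sin\tau\re\D z^2 .
\end{equation}

\subsection{Holonomy}

Write $\lambda=e^s$, now with $s\in\C$, and let $\Omega$ be the complement
in $\C$ of the horizontal slits
\[
[-\rho,\rho]\pm i\delta+\tfrac{2\pi i}{3}\Z .
\]
Note that $\Omega$ is connected and contains the real axis.  The ends of
the slits are the zeros of
\[
Y^2=(\cosh3s-\cosh3\sigma)(\cosh3s-\cosh3\bar\sigma)
=\frac{a(\lambda)}{4\lambda^6},
\]
so there is a single-valued branch $Y$ on $\Omega$ which is positive on
$\R$.  It is even and has period $2\pi i/3$.  Each $\xi\in\cP$ has
eigenvalues $\pm\mu$, where $\mu=ie^{5s/2}Y$.

Call a function
\[
g(s)=\tfrac14e^{-7s/2}+ce^{-s/2}+c'e^{5s/2},\qquad c,c'\in\R,
\]
\emph{normalised} if $g\,\D s/Y$ has zero period around the slit from
$-\bar\sigma$ to $\sigma$.  By symmetry, all periods then vanish and
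\[
p(s)=\int_s^{+\infty}\frac{g}{Y}\,\D s
\]
is single-valued on $\Omega$.  It satisfies
\begin{equation}\label{eq:psym}
p(\bar s)=\overline{p(s)},\qquad
p(s+\tfrac{2\pi i}3)=\epsilon^{-1}p(s),\qquad
p(-\bar\sigma)=p(\sigma)=:Z.
\end{equation}
Moreover, as $\re s\to-\infty$,
\begin{equation}\label{eq:pasym}
p(s)=e^{-s/2}\bigl(1+O(\lambda^3)\bigr),\quad p(-s)=O(e^{s/2}),\quad
\mu=\tfrac i2e^{-s/2}\bigl(1+O(\lambda^3)\bigr),
\end{equation}
where a constant of integration is excluded by \eqref{eq:psym}.

\begin{defn}
The triple $(\sigma,g,s_0)$ is \emph{admissible} if $g$ is normalised,
$s_0>0$ and
\[
P:=p(s_0)=p(-s_0)>0,\qquad Z/P\in\Q(\omega).
\]
\end{defn}

Given such a triple, choose an integer $N>0$ with $NZ/P\in\Z[\omega]$ and
set
\[
\Lambda=\frac{4\pi N}{P}\,\Z[\omega],\qquad
h_\gamma(s)=\tfrac i2\bigl(\gamma p(s)+\bar\gamma p(-s)\bigr),\qquad
M_\gamma=\exp\Bigl(\frac{h_\gamma}{\mu}\,\xi\Bigr).
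\]

\begin{prop}\label{th:holonomy}
For all $\xi\in\cP$ and $\gamma\in\Lambda$, we have
$F(z+\gamma)=M_\gamma F(z)$.  Moreover $M_\gamma=1$ at the three points
$\lambda_j=e^{-s_0}\omega^j$.  Thus $u_\xi$ and the three immersions
$f_{\lambda_j}$ are $\Lambda$-periodic.
\end{prop}

\begin{proof}
By \eqref{eq:psym}, $h_\gamma$ takes the same value at both ends of any
slit, namely $i\re(\gamma\epsilon^{-j}Z)$ or
$i\re(\gamma\epsilon^{-j}\bar Z)$ for some $j$.  Its value at
$-s_0+2\pi ij/3$ is $i\re(\gamma\epsilon^{-j}P)$.  Since
$\epsilon\in\Z[\omega]$ and $\re\Z[\omega]=\half\Z$, all these numbers
lie in $2\pi i\Z$.  In particular, $M_\gamma=1$ at each $\lambda_j$.

Both $h_\gamma$ and $\mu$ change sign under $s\mapsto s+2\pi i$, so
$M_\gamma$ is a function of $\lambda$.  Let $e$ be an end of a slit.  The
boundary values of $h_\gamma-h_\gamma(e)$ on the two sides of the slit
are opposite, as are those of $\mu$, and the quotient is bounded at the
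ends.  This quotient therefore extends holomorphically across the slit.
As $h_\gamma(e)\in2\pi i\Z$, we have
$M_\gamma=\exp\bigl((h_\gamma-h_\gamma(e))\xi/\mu\bigr)$, and so
$M_\gamma$ is holomorphic on $\C^\times$.

For imaginary $s\in\Omega$, $Y$ is real, so that $K=i\xi/\mu$ is
skew-Hermitian with $K^2=-1$, and
\begin{equation}\label{eq:circle}
M_\gamma=\exp\bigl(\re(\gamma p(s))\,K\bigr).
\end{equation}
Hence $M_\gamma$ is unitary on the circle.

Finally, \eqref{eq:pasym} gives $h_\gamma/\mu=\gamma+O(\lambda)$.  Thus
$M_+=M_\gamma^{-1}\exp(\gamma\xi)$ is holomorphic at $\lambda=0$, where it
is upper triangular and unipotent.  Now
\[
\exp\bigl((z+\gamma)\xi\bigr)=M_\gamma\exp(z\xi)M_+
=\bigl(M_\gamma F(z)\bigr)\bigl(F_+(z)M_+\bigr),
\]
and uniqueness of the factorisation gives the result.
\end{proof}

\subsection{Breaking the symmetry}

The spectral curve is symmetric but most of the functions $u_\xi$ are
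not.  Let $D_6$ be the group of order twelve generated by
$z\mapsto\epsilon z$ and $z\mapsto\bar z$.

\begin{prop}\label{th:generic}
Given an admissible triple, there is $\xi\in\cP$ such that $u_\xi$ is not
invariant under any Euclidean motion whose linear part lies in
$D_6\setminus\{1\}$.
\end{prop}

\begin{proof}
First, $u_\xi$ determines $\xi$.  Indeed, it determines $F$ and so
$M_\gamma=\cosh h_\gamma+(\sinh h_\gamma)\xi/\mu$, and $\sinh h_\gamma$
does not vanish identically for $\gamma\neq0$.

Next, the operations
\[
\xi(\lambda)\mapsto
\epsilon\,\mathrm{Ad}\diag(\epsilon^{1/2},\epsilon^{-1/2})\,
\xi(\omega\lambda),\qquad
\xi(\lambda)\mapsto\mathrm{Ad}\diag(1,-1)\,\overline{\xi(\bar\lambda)}
\]
preserve $\cP$, and the corresponding automorphisms of the loop group
preserve both Iwasawa factors.  Composing them, we get, for each
$T\in D_6$, a map $\Sigma_T:\cP\to\cP$ with
\[
u_{\Sigma_T\xi}=u_\xi\circ T,\qquad
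\bz\cdot\Sigma_T\xi=\Sigma_T(\tilde T\bz\cdot\xi).
\]
Here $\tilde T$ is real-linear and is given on our two generators by
$z_j\mapsto\epsilon^{2j+1}z_j$ and $z_j\mapsto\bar z_j$.  In particular,
$\tilde T$ acts non-trivially on $z_2$ whenever $T\neq1$.

Fix $\xi\in\cP$ and $T\neq1$.  Suppose that $u_{\bz\cdot\xi}$ is
invariant under a motion with linear part $T$.  Then
$\Sigma_T(\bz\cdot\xi)=(\bz+(v,0,0))\cdot\xi$ for some $v\in\C$, that is,
\[
\Sigma_T\xi=\bigl(\bz-\tilde T^{-1}\bz+(v,0,0)\bigr)\cdot\xi .
\]
By Lemma~\ref{th:action}, this confines the last coordinate of
$\bz-\tilde T^{-1}\bz$ to a countable set.  That coordinate is a non-zero
real-linear function of $\bz$, so such $\bz$ form a null set.  Thus almost
every $\bz\cdot\xi$ has the required property.
\end{proof}

\section{The period problem}\label{sec:period}

We find admissible triples by letting $\delta\to0$, so that the roots of
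$a$ collide in pairs.  In this section, $L=\log(1/\delta)$ and $\rho$
ranges over a compact interval $[\rho_1,\rho_2]\subset(0,\infty)$ with
$\rho_1<\rho_2$.  All estimates are uniform in $\rho$ as $\delta\to0$.

\subsection{Normalisation}

Near $s=\rho$, we may write
\[
Y=\sqrt{(s-\rho)^2+\delta^2}\;W(s),
\]
where $W$ is analytic in $(s,\rho,\delta)$, even in $\delta$ and positive
for real $s$.  At $\delta=0$, $W=(\cosh3s-\cosh3\rho)/(s-\rho)$, so that
$W(\rho)=3\sinh3\rho+O(\delta^2)$.  For an entire function $g$ which is
real on $\R$, integration along the vertical segment gives
\begin{equation}\label{eq:V}
\begin{split}
V[g]:=\int_\rho^\sigma\frac gY\,\D s
&=i\int_0^1\frac{(g/W)(\rho+i\delta x)}{\sqrt{1-x^2}}\,\D x\\
&=\frac{i\pi}2(g/W)(\rho)-\delta\,(g/W)'(\rho)+O(\delta^2).
\end{split}
\end{equation}
Set $\check g(s)=g(-s)$.  Up to sign, the period around the slit is twice
the integral along the path
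$-\bar\sigma\to-\rho\to\rho\to\sigma$.  So $g$ is normalised exactly when
\begin{equation}\label{eq:norm}
\overline{V[\check g]}+\int_{-\rho}^{\rho}\frac gY\,\D s+V[g]=0 .
\end{equation}

Write $g=g_0+c_+g_++c_-g_-$ with $c_\pm\in\R$.  Here
\[
g_0=\half e^{-s/2}(\cosh3s-\cosh3\rho),
\]
while $g_\pm$ are the real linear combinations of $e^{-s/2}$ and
$e^{5s/2}$ with $g_\pm(\pm\rho)=3\sinh3\rho$ and $g_\pm(\mp\rho)=0$.

On the real axis, $e^{s/2}g_0/Y$ is bounded.  It tends to $-\half$ for
$|s|<\rho$ and to $\half$ for $s>\rho$.  Together with the expression for
$Y$ near $\pm\rho$, this yields
\begin{equation}\label{eq:integrals}
\begin{aligned}
\int_{-\rho}^\rho\frac{g_0}Y&=-2\sinh\tfrac\rho2+o(1),&
\int_{-\rho}^\rho\frac{g_\pm}Y&=L+O(1),\\
\int_\rho^\infty\frac{g_0}Y&=e^{-\rho/2}+o(1),&
\int_\rho^\infty\frac{g_+}Y&=L+O(1),\qquad
\int_\rho^\infty\frac{g_-}Y=O(1).
\end{aligned}
\end{equation}
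The imaginary and real parts of \eqref{eq:norm} are therefore linear
equations of the form
\begin{align*}
(1+O(\delta^2))\,c_+-(1+O(\delta^2))\,c_-&=O(\delta^2),\\
(L+O(1))\,c_++(L+O(1))\,c_-&=2\sinh\tfrac\rho2+o(1).
\end{align*}
For small $\delta$, these have a unique solution.  It depends continuously
on $\sigma$, and $Lc_\pm=\sinh\frac\rho2+o(1)$.  From now on, $g$ is this
normalised function.

\subsection{The point $s_0$}

From \eqref{eq:integrals},
\[
p(\rho)=e^{-\rho/2}+\sinh\tfrac\rho2+o(1)=\cosh\tfrac\rho2+o(1).
\]
We also have
\[
p(\rho)=Z+V[g],\qquad p(-\rho)=Z-\overline{V[\check g]},
\]
and both of these numbers are real.  Since $c_\pm\to0$, we have
$(g/W)'(\rho)=\half e^{-\rho/2}+o(1)$ and
$(\check g/W)'(\rho)=\half e^{\rho/2}+o(1)$.  So \eqref{eq:V} gives
\begin{equation}\label{eq:values}
\begin{gathered}
\im Z=-\frac{\pi}{2L}\bigl(\sinh\tfrac\rho2+o(1)\bigr),\\
p(\rho)=\re Z-\tfrac\delta2\bigl(e^{-\rho/2}+o(1)\bigr),\qquad
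p(-\rho)=\re Z+\tfrac\delta2\bigl(e^{\rho/2}+o(1)\bigr).
\end{gathered}
\end{equation}

Now put $s=\rho+\delta^2Lx$ with $x$ real and
$|x|\leq\coth\frac{\rho_1}2$.  On this interval,
\[
\sqrt{(s-\rho)^2+\delta^2}=\delta(1+o(1)),\qquad
g/W=c_++O(\delta^2L),\qquad \check g/W=c_-+O(\delta^2L),
\]
and therefore
\[
\frac{\D}{\D x}\,p(\pm s)=\mp\delta\bigl(\sinh\tfrac\rho2+o(1)\bigr).
\]
It follows that $p(-s)-p(s)$ is strictly increasing in $x$ and that
\begin{align*}
p(-s)-p(s)&=\delta\bigl(\cosh\tfrac\rho2+2x\sinh\tfrac\rho2+o(1)\bigr),\\
p(-s)+p(s)&=2\re Z+\delta\bigl(\sinh\tfrac\rho2+o(1)\bigr).
\end{align*}
The first expression has exactly one zero in our interval, at
$x=-\half\coth\frac\rho2+o(1)$.  The corresponding $s_0=\rho+o(1)$ depends
continuously on $\sigma$.  For $P=p(\pm s_0)$, the second expression gives
\[
P-\re Z=\tfrac\delta2\bigl(\sinh\tfrac\rho2+o(1)\bigr),\qquad
P=\cosh\tfrac\rho2+o(1)>0 .
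\]

\subsection{Rationality}

Combining the last display with \eqref{eq:values}, we see that the
continuous function $\Phi(\sigma)=1-Z/P$ satisfies
\[
\re\Phi=\frac\delta2\bigl(\tanh\tfrac\rho2+o(1)\bigr),\qquad
\im\Phi=\frac\pi{2L}\bigl(\tanh\tfrac\rho2+o(1)\bigr).
\]
On the strip $0<\re\Phi<1$, introduce coordinates
\[
U_1=-\log\re\Phi,\qquad U_2=\tfrac2\pi\,U_1\im\Phi .
\]
Then $U_1=L+O(1)$ and $U_2=\tanh\frac\rho2+o(1)$.

Consider the rectangle $L_0\leq L\leq2L_0$, $\rho_1\leq\rho\leq\rho_2$,
with $L_0$ large.  Let $(U_1^*,U_2^*)$ be any point sufficiently close to
$\bigl(\frac32L_0,\tanh\frac{\rho_1+\rho_2}4\bigr)$.  Then $U_1-U_1^*$
has opposite signs on the sides $L=L_0$ and $L=2L_0$, while $U_2-U_2^*$
has opposite signs on the other two sides.  By the Poincar\'e--Miranda
theorem, the two functions have a common zero.  Thus the image of the
rectangle under $\Phi$ has non-empty interior and so meets the dense set
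$\Q(\omega)$.

Since $[\rho_1,\rho_2]$ was arbitrary, we arrive at:

\begin{thm}\label{th:period}
Admissible triples $(\sigma,g,s_0)$ exist, and the values of $s_0$ which
occur are dense in $(0,\infty)$.
\end{thm}

\section{Bonnet tori}\label{sec:tori}

Fix an admissible triple, with lattice $\Lambda$, and choose $\xi$ as in
Proposition~\ref{th:generic}.  Put
\[
u=u_\xi,\qquad \ell=\sinh s_0,\qquad H=\coth s_0,\qquad
\I=\ell^2e^{2u}|\D z|^2 .
\]

\subsection{Constant mean curvature}

By Proposition~\ref{th:holonomy} and \eqref{eq:H3}, the three maps
$f_{\lambda_j}$ are isometric immersions of $(\C/\Lambda,\I)$ with second
fundamental forms
\[
H\,\I+\ell\re(\omega^{-j}\D z^2).
\]
Suppose that two of them, with indices $j\not\equiv j'$ modulo $3$, have
congruent images.  Then Lemma~\ref{th:images} supplies a Euclidean motion
$\iota$ with
\begin{equation}\label{eq:forbidden}
u\circ\iota=u,\qquad
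\iota^*\re(\omega^{-j'}\D z^2)=\re(\omega^{-j}\D z^2).
\end{equation}
The second equation places the linear part of $\iota$ in
$D_6\setminus\{1\}$, so that the first contradicts the choice of $\xi$.
Together with Theorem~\ref{th:period}, this proves
Theorem~\ref{th:B}.\qed

\subsection{Non-constant mean curvature}

Write $\omega=c_1+ic_2$, so that $c_1=-\half$ and $c_2=\frac{\sqrt3}2$.
The immersions $f_{\lambda_{\pm1}}$ have Bonnet data
$(\I,H,\ell c_1,\ell c_2)$ which close on $\Lambda$.  We shall apply
Theorem~\ref{th:darboux} to these data, taking our solution of
\eqref{eq:system} from a coordinate function of the surface $G_\tau$ in
$S^3$, for small $\tau\in(0,\delta)$.

\subsubsection{A periodic coordinate function}

Identify $\R^4$ with the quaternions.  Let $K_\pm$ be the values of
$K=i\xi/\mu$ at $s=\pm i\tau$; these are unit imaginary quaternions.
Translation by $\gamma\in\Lambda$ acts on $G_\tau$ and its normal by the
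rotation
\[
v\mapsto M_\gamma(e^{i\tau})\,v\,M_\gamma(e^{-i\tau})^{-1}.
\]
According to \eqref{eq:circle}, this preserves the $2$-plane
\[
\Pi_\tau=\{v:K_+v=-vK_-\}
\]
and turns it through the angle $2\re\gamma\,\re p(i\tau)$.

The function $p(s)+p(-s)$ is not constant, by \eqref{eq:pasym}.  There are
therefore arbitrarily small $\tau>0$ with $\re p(i\tau)\in P\Q$, and we
only consider these.  For such $\tau$, a sublattice $\Lambda_\tau$ of
finite index in $\Lambda$ acts trivially on $\Pi_\tau$.

By \eqref{eq:S3}, the rescaled surface $(\ell/\sin\tau)G_\tau$ has metric
$\I$.  It lies in a sphere of curvature $C$ and has second fundamental
form $\II'$, where
\[
C=\frac{\sin^2\tau}{\ell^2},\qquad
\II'=H'\,\I+\ell\re\D z^2,\qquad H'=\frac{\cos\tau}{\ell}.
\]
Let $w$ and $n$ be the components of this surface and of its unit normal
along a unit vector of $\Pi_\tau$.  They are real analytic and
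$\Lambda_\tau$-periodic, and they satisfy
\begin{equation}\label{eq:w}
\Hess w=n\,\II'-Cw\,\I,\quad \D n=-\II'(\grad w,\cdot),\quad
|\grad w|^2+n^2+Cw^2=1 .
\end{equation}
The function $w$ is not constant since $G_\tau$ has no umbilics.

Moreover, \emph{$w$ is bounded on $\C$, uniformly as $\tau\to0$}.  Indeed,
the projection of $G_\tau(z)$ onto $\Pi_\tau$ has $\Lambda$-periodic
length and is smooth in $(\tau,z)$ for $|\tau|<\delta$.  It vanishes at
$\tau=0$, where $G_0=1$ and $\Pi_0$ consists of imaginary quaternions.  It
is therefore $O(\tau)$, uniformly in $z$.

\subsubsection{The Darboux transform}

Define constants
\[
m=\frac{c_1H-H'}{c_2}<0,\qquad b_1=c_1H'-H,\qquad b_2=c_2H'+m .
\]
These are chosen so that
\[
\II_1=c_1\II'-b_1\I,\qquad \II_2-m\I=c_2\II'-b_2\I,\qquad
b_1c_1+b_2c_2=0 .
\]
As $H^2-1=1/\ell^2$, we also have
\[
b^2:=b_1^2+b_2^2=H^2+m^2-H'^2=1+m^2+C .
\]
Now set
\[
w_0=\sqrt{\frac{b^2}{(1+m^2)C}},\qquad w_1=\frac{1+m^2}{b^2}\,w_0,
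\]
and
\[
\varphi=w+w_0,\qquad \nu_a=c_an+b_a(w+w_1).
\]
The equations for $\D\nu_a$ in \eqref{eq:system} follow at once from
\eqref{eq:w}.  The right-hand side of the remaining equation is
\[
n\,\II'+\bigl((1+m^2)(w+w_0)-b^2(w+w_1)\bigr)\I=n\,\II'-Cw\,\I,
\]
as required.  Finally, $w_0-w_1=Cw_0/b^2$, so the two sides of
\eqref{eq:null} differ by
\[
|\grad w|^2+n^2+Cw^2-(1+m^2)\,w_0(w_0-w_1)=0 .
\]

The quantities $\chi$ and $k$ of Theorem~\ref{th:darboux} are
\[
\chi=c_2\bigl(n+H'(w+w_1)\bigr)-m(w_0-w_1),\qquad
k=\Bigl(H+\frac{mc_1}{c_2}\Bigr)(w_0-w_1).
\]
In particular, $k$ is a positive constant.  As $\tau\to0$, we have
$w_0\to\infty$ and $w_0-w_1\to0$, while $w$ and $n$ stay bounded.  Thus
$k\to0$ and, uniformly on $\C$,
\[
\varphi\to\infty,\qquad \chi/\varphi\to c_2/\ell .
\]
For small $\tau$, then, $\varphi$ and $\chi$ are nowhere zero.
Theorem~\ref{th:darboux} now provides real analytic immersions
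$\hat f^\pm:\C/\Lambda_\tau\to H^3$ with Bonnet data
\[
\hat\I=\Bigl(\frac{c_2\varphi}{\chi}\Bigr)^2e^{-2u}|\D z|^2,\qquad
\hat H=H-\frac k\varphi,\qquad
\hat A=\ell\Bigl(c_1+\frac{c_2k}{\chi}\Bigr),\qquad \hat B=\ell c_2 .
\]
Their common mean curvature $\hat H$ is not constant, because $k\neq0$
and $w$ is not constant.

\subsubsection{The images}

Suppose that $\hat f^+$ and $\hat f^-$ have congruent images for a
sequence of $\tau$ tending to $0$.  Since $\hat H>0$ for small $\tau$,
Lemma~\ref{th:images} gives Euclidean motions $\iota_\tau$ with
$\iota_\tau^*\hat\I=\hat\I$ and $\iota_\tau^*\hat\II^-=\hat\II^+$.

The data $(\hat\I,\hat H,\hat A,\hat B)$ converge, uniformly on $\C$, to
\[
(\ell^2e^{-2u}|\D z|^2,\ H,\ \ell c_1,\ \ell c_2),
\]
and this limit is $\Lambda$-periodic.  Along a subsequence, the linear
parts of the $\iota_\tau$ converge, and so do their translation parts
modulo $\Lambda$.  The limiting motion satisfies \eqref{eq:forbidden} with
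$j=1$ and $j'=-1$, which we have seen to be impossible.  So the images are
not congruent once $\tau$ is small enough, and Theorem~\ref{th:A} is
proved.\qed

\begin{rem}
The construction shows that the mean curvature in Theorem~\ref{th:A} may
be taken uniformly close to any prescribed constant greater than $1$.
\end{rem}

\begin{rem}
We make no claim about constant mean curvature in $\R^3$.  Formally, this
is the case $s_0=0$, where $p(s_0)=p(-s_0)$ becomes $p'(0)=0$.  We solved
the former equation for $s_0$, but the latter is a condition on $\sigma$.
No open set of values of $Z/P$ is then available, so our density argument
does not apply, and the Euclidean question of \cite{BHS} remains open.
\end{rem}

\end{document}
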